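# exp(cN²) graphs are determined by their spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every graph on $n$ vertices is an induced subgraph of a regular graph on $O(n)$ vertices that is determined by its adjacency spectrum. The same graph is determined by its distance spectrum, and by the spectrum of each of the four associated Laplacians. Consequently, at least $e^{cN^2}$ graphs on $N$ vertices are determined by their spectrum. The best previous bound, due to Koval and Kwan, was $e^{cN}$. The order $N^2$ of the exponent is optimal.

## 1. Introduction

Graphs are finite and simple. We write $A$, $L$, $Q$ for the adjacency, Laplacian and signless Laplacian matrices. A connected graph also has a distance matrix $D$, a distance Laplacian $D^L=\operatorname{diag}(D\mathbf 1)-D$, and a distance signless Laplacian $D^Q=\operatorname{diag}(D\mathbf 1)+D$.

A graph is *determined by its $M$-spectrum* if every graph with the same $M$-spectrum is isomorphic to it. For the three distance matrices, the comparison is with all connected graphs. The terms *cospectral* and *DS* (determined by spectrum) refer to $M=A$.

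Spectra can miss basic structure. For example, Gong, Wang and Wang [3] recently showed that the distance spectrum does not determine bipartiteness. The central question of the area is how common such failures are. The conjecture of van Dam and Haemers [2, 5] says that almost all of the $2^{(1/2-o(1))N^2}$ graphs on $N$ vertices are DS. The known lower bounds are on a much smaller scale.

- Koval and Kwan [10] proved that at least $e^{cN}$ graphs are DS, improving earlier bounds of the form $e^{c\sqrt N}$. They obtained the same bound for $Q$.
- For $L$, an exponential bound follows from work of Hammer and Kelmans [7].
- For $D$, the theorem of Jin and Zhang [9] on complete multipartite graphs gives $e^{c\sqrt N}$. We know of no bound of larger order.

Xiang [14] recently proved that almost all graphs are determined by the *pair* consisting of their spectrum and that of their complement. This does not bound the number of graphs determined by one spectrum.

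Koval and Kwan [10, §1.1] explain why even $\exp(N^{1+\varepsilon})$ seems to require new ideas. They also ask for superexponential bounds for $L$ and $Q$, and for lower bounds on the number of distinct spectra. We determine the order of the exponent in all these problems.

**Theorem 1.** *There is an absolute constant $C$ with the following property. For every graph $G$ on $n\ge1$ vertices and every $N\ge Cn$, there is a regular graph of diameter two on $N$ vertices that contains $G$ as an induced subgraph and is determined by the spectrum of each single one of $A,L,Q,D,D^L,D^Q$.*

**Corollary 2.** *There is $c>0$ such that, for all large $N$ and each of these six matrices, at least $e^{cN^2}$ non-isomorphic graphs on $N$ vertices are determined by the spectrum of that matrix. In particular, there are $e^{\Theta(N^2)}$ distinct spectra.*

*Proof.* Put $n=\lfloor N/C\rfloor$. A graph on $N$ vertices contains at most $N^n$ of the $2^{\binom n2}$ labelled graphs on $n$ vertices as induced subgraphs. So Theorem 1 gives at least $2^{\binom n2}/N^n$ graphs. ∎

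The constant $c$ is very small, and we do not prove the van Dam–Haemers conjecture itself.

**Outline.** In Section 2 we embed $G$ in a regular graph whose integer lattice is generated by the walks from a bounded number of marked vertices. Such a graph is determined by the walk counts between its marked vertices. In Section 3 we attach to each marked vertex the complement of a bouquet of cycles. Section 4 uses the smallest Laplacian eigenvalues to show that every cospectral graph has the same overall shape. Section 5 recovers the cycle lengths, and then the walk counts, from the characteristic polynomial. Section 6 treats the distance matrices.

**Sources of ideas.** Using the lattice of walks to force an orthogonal similarity to be a permutation is due to Wang and Xu [13]. The $\mathbb Z[x]$-module viewpoint is developed in [11, 14]. Section 2 also uses vertex exposure as in Costello, Tao and Vu [1], Halász's Fourier method [6], and the device of bounding the number of bad primes by the size of a determinant, as in [12, 14]. Section 5 is in the spirit of the inverse spectral results [4, 8].

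The proof relies only on textbook linear algebra and the following standard facts (see [2]).

- A graph with the same $A$-, $L$- or $Q$-spectrum as a $d$-regular graph is $d$-regular and has the same number of components.
- If a $d$-regular graph on $N$ vertices has eigenvalues $d,\lambda_2,\dots,\lambda_N$, then its complement has eigenvalues $N-1-d,-1-\lambda_2,\dots,-1-\lambda_N$.

Thus, if a regular graph is DS, then it and its complement are determined by each of $A,L,Q$.

Throughout, $J$ is an all-ones matrix, $\mathbf 1$ is an all-ones vector, and
$$k=4\cdot56\cdot57=12768.$$

## 2. Regular graphs with a bounded generating set

A set $T\subseteq V(X)$ *generates* the graph $X$ if the vectors $A(X)^ae_v$, for $a\ge0$ and $v\in T$, span $\mathbb Z^{V(X)}$ over $\mathbb Z$. We use three simple facts.

**(G1)** If, for every prime $p$, no eigenvector of $A(X)$ over $\overline{\mathbb F}_p$ vanishes on $T$, then $T$ generates $X$. Indeed, otherwise the span is proper modulo some $p$. Its annihilator over $\overline{\mathbb F}_p$ is then a nonzero invariant subspace, so it contains an eigenvector.

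**(G2)** If $T$ generates $X$, every eigenvalue of $X$ has multiplicity at most $|T|$, because no eigenvector vanishes on $T$.

**(G3)** Adding edges inside $T$ preserves generation, because it does not change which subgroups containing $\mathbb Z^T$ are invariant.

**Proposition 3.** *Let $r$ be sufficiently large. Every graph $G$ with at most $r/40$ vertices is an induced subgraph of an $r$-regular graph $X$ on $2r+6$ vertices that has a generating set $T$ of size $k$. Moreover, $T$ is disjoint from the copy of $G$ and can be partitioned into non-adjacent pairs.*

Put $m=r+3$. Call a symmetric $m\times m$ matrix $S$ *admissible* if $S_{ij}=0$ when $i-j\equiv0,\pm1\pmod m$, and $S_{ij}=\pm1$ otherwise. Write $S_t$ for its leading $t\times t$ block.

**Lemma 4.** *Let $m$ be large and $t_0=\lfloor m/20\rfloor$. Any prescribed block $S_{t_0}$ with the admissible pattern extends to an admissible $S$ such that, for every odd prime $p$, no eigenvector of $S$ over $\overline{\mathbb F}_p$ vanishes on the last $k/2$ coordinates.*

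*Proof of Proposition 3 from Lemma 4.* Label the vertices of $G$ by $2,4,\dots,2|V(G)|\le t_0$. For two such labels, prescribe $S_{ij}=1$ if they are adjacent and $S_{ij}=-1$ otherwise. Complete $S_{t_0}$ arbitrarily and apply Lemma 4.

Let $X$ have vertex set $[m]\times\{\pm1\}$, with $(i,\varepsilon)\sim(j,\varepsilon')$ exactly when $S_{ij}=\varepsilon\varepsilon'$. This graph is $r$-regular and contains an induced copy of $G$ on vertices of the form $(i,1)$. Let $T$ consist of the non-adjacent pairs $(i,\pm1)$ with $i>m-k/2$.

Suppose that a $\theta$-eigenvector $y$ of $X$ over $\overline{\mathbb F}_p$ vanishes on $T$. The numbers $w_i=y(i,1)+y(i,-1)$ satisfy
$$\theta w_i=\sum_jw_j-w_{i-1}-w_i-w_{i+1}.$$
Three consecutive $w_i$ vanish, so $\sum_jw_j=0$. The recurrence then gives $w=0$.

Hence $z_i=y(i,1)=-y(i,-1)$ defines an eigenvector of $S$ vanishing on the last $k/2$ coordinates. For odd $p$ this contradicts Lemma 4. For $p=2$, the vector $z$ satisfies the same recurrence as $w$, so $z=0$, again a contradiction. Now apply (G1). ∎

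*Proof of Lemma 4.* Choose the unprescribed signs on and above the diagonal independently and uniformly. Put $s=\lfloor\sqrt m\rfloor$ and $t_1=\lfloor m/10\rfloor$. A *pair* $(p,\theta)$ consists of an odd prime $p$ and an element $\theta\in\overline{\mathbb F}_p$. Orthogonality refers to the bilinear form $y^{\mathsf T}y'$.

Call $S_t$ *spread* if, for every odd prime $p$ and every $Z\subseteq[t]$ with $|Z|\le s$, there is no nonzero $y\in\mathbb F_p^t$ with both $y$ and $S_ty$ supported in $Z$.

**Claim A.** *With probability at least $1-2^{-m/25+o(m)}$, all $S_t$ with $t\ge t_1$ are spread.*

Fix a nonempty $Z\subseteq[m]$ with $|Z|\le s$. At least $m/25$ indices in $(t_0,t_1]$ have cyclic distance at least two from $Z$. The corresponding rows, restricted to $Z$, are independent uniform sign vectors. Expose them one at a time, and let $\Lambda\subseteq\mathbb Z^Z$ be the lattice generated so far.

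If $2e_z\notin\Lambda$ for some $z\in Z$, then the next row lies outside $\Lambda$ with probability at least $1/2$. Indeed, two sign vectors differing only at $z$ cannot both lie in $\Lambda$.

On the other hand, $\Lambda$ can grow at most $s+s\log_2s$ times. Its covolume in its real span is always at least $1$. It is multiplied by at most $\sqrt s$ when the rank increases, and it is at least halved at any other enlargement.

Comparison with a binomial distribution shows that the final lattice contains $2\mathbb Z^Z$, except with probability $2^{-m/25+o(m)}$. In that case these rows have rank $|Z|$ modulo every odd prime. A union bound over the $2^{o(m)}$ sets $Z$ proves the claim.

**Claim B.** *Let $\mathcal B\subseteq\{0,\pm1\}^t$, and suppose that no eigenvector of $S_t$ over $\overline{\mathbb F}_3$ is orthogonal to $\mathcal B$. Then at most $m^2\log_2m$ pairs $(p,\theta)$ admit a $\theta$-eigenvector of $S_t$ orthogonal to $\mathcal B$.*

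The vectors $S_t^ab$, for $0\le a<t$ and $b\in\mathcal B$, span $\mathbb F_3^t$ by the argument for (G1). Their Euclidean norms are at most $m^m$. By Hadamard's inequality, they generate a subgroup of $\mathbb Z^t$ of index at most $m^{m^2}$.

Suppose that $n_p$ values of $\theta$ occur at the prime $p$. The corresponding eigenvectors are linearly independent and annihilate this subgroup, so $p^{n_p}$ divides its index. Thus $\sum_pn_p\le m^2\log_2m$.

By a *random column* we mean a vector with at most one prescribed zero entry, whose other entries are independent uniform signs.

**Claim C.** *Fix a spread matrix $S_t$ with $t\ge t_1$, and a set of at most $m^3$ pairs. For each of these pairs, let $E_{p,\theta}\subseteq\mathbb F_p(\theta)^t$ be a subspace of the $\theta$-eigenspace. Let $b_1,\dots,b_g$ be independent random columns, where $g\dim E_{p,\theta}\ge56$ for each pair. With probability at least $0.99$, no $E_{p,\theta}$ is orthogonal to all of $b_1,\dots,b_g$.*

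Fix a pair, put $E=E_{p,\theta}$, and let $\delta=[\mathbb F_p(\theta):\mathbb F_p]$. Let $U\subseteq\mathbb F_p^t$ be the image of $E$ under the coordinatewise field trace. Since $\operatorname{Tr}(\theta^ay)=S_t^a\operatorname{Tr}(y)$, the space $U$ is invariant and the trace is injective on $E$. So $\dim U=\delta\dim E$. An integer vector orthogonal to $E$ is orthogonal to $U$.

If $|Z|\le s$, the map $y\mapsto(y|_{Z^c},(S_ty)|_{Z^c})$ is injective. Hence restriction to $Z^c$ has rank at least $\frac12\dim U$ on $U$. Put
$$\rho=\min\{\lceil\tfrac12\dim U\rceil,\lceil8\ln m\rceil\},\qquad h=\lfloor m^{1/3}\rfloor .$$
Let $b$ be a random column. Since $h\rho+1\le s$, we can greedily choose disjoint $\rho$-sets $I_1,\dots,I_h$, avoiding the zero entry of $b$, such that each restriction $U\to\mathbb F_p^{I_a}$ is onto. Fourier inversion and Hölder's inequality give
$$\Pr(b\perp U)\le\mathbb E_{y\in U}\prod_{a=1}^h\prod_{i\in I_a}\Big|\cos\frac{2\pi y_i}p\Big|\le\Big(\mathbb E_{x\in\mathbb F_p}\Big|\cos\frac{2\pi x}p\Big|^h\Big)^{\rho}.$$
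As $p$ is odd and $m$ is large, the last average is at most
$$\frac1p+\int_{-1/2}^{1/2}\cos^h(\pi x)\,dx\le\frac1p+\frac1{\sqrt h}\le\max\{p^{-1/2},m^{-1/7}\}.$$
Either $\rho\ge8\ln m$ or $g\rho\ge28\delta$. In both cases, all $g$ columns are orthogonal to $E$ with probability at most $p^{-14\delta}+m^{-4}$.

There are at most $p^\delta$ elements of degree $\delta$ over $\mathbb F_p$. The total failure probability is therefore at most $\sum_{a\ge3}a^{-13}+1/m<0.01$. This proves Claim C.

**Reducing all multiplicities.** Let $\nu_t(p,\theta)$ be the dimension of the $\theta$-eigenspace of $S_t$, and let $b\in\{0,\pm1\}^t$ be the column added to form $S_{t+1}$. Always $\nu_{t+1}\le\nu_t+1$. If $b$ is not orthogonal to the eigenspace, then $\nu_{t+1}=\nu_t-1$. To see this, note that an eigenvector $(y,y_0)$ of $S_{t+1}$ satisfies $(\theta I-S_t)y=y_0b$. Pairing with the old eigenspace gives $y_0=0$, and the last row then says $b^{\mathsf T}y=0$.

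Put $t_2=m-k/2$. At each time $t\in[t_1,t_2)$, the *targets* are:

- all pairs $(3,\theta)$ with $\nu_t(3,\theta)\ge56$;
- if $\max_\theta\nu_t(3,\theta)\le56$, also all pairs with $\nu_t(p,\theta)\ge57$.

There are at most $m$ targets of the first kind. If $\max_\theta\nu_t(3,\theta)\le56$, the rational canonical form shows that the $\mathbb F_3[S_t]$-module $\mathbb F_3^t$ has 56 generators. Lift them to $\{0,\pm1\}^t$. Every eigenspace of dimension at least 57 contains an eigenvector orthogonal to these lifts. So Claim B shows that there are at most $m^3$ targets in total.

Say that step $t$ *fails* if $S_t$ is spread and the new column is orthogonal to the eigenspace of some target. By Claim C, each step fails with conditional probability at most $0.01$. So no step fails with probability at least $0.99^m$, which exceeds $2^{-m/25+o(m)}$. By Claim A, there is an outcome in which no step fails and all $S_t$ with $t_1\le t\le t_2$ are spread. Fix the block $S_{t_2}$ of this outcome.

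The quantity $\max_\theta\nu_t(3,\theta)$ decreases at each step until it is at most 56, and it then stays at most 56. This happens by time $2t_1$. From then on, $\max_{p,\theta}\nu_t(p,\theta)$ decreases until it is at most 57, and it stays at most 57. This happens by time $4t_1<t_2$.

**The last columns.** We now choose the first $t_2$ entries of the remaining $k/2=114\cdot56$ columns, in 114 batches of 56. At any stage, let $E_{p,\theta}$ be the part of the $\theta$-eigenspace of $S_{t_2}$ orthogonal to the columns chosen so far.

By Claim C, we can choose each of the first 57 batches to reduce the dimension of every nonzero $E_{3,\theta}$. After these batches all $E_{3,\theta}$ vanish. By Claim B, at most $m^3$ of the spaces $E_{p,\theta}$ remain nonzero. By Claim C, we can choose each of the last 57 batches to reduce all their dimensions. At the end, every $E_{p,\theta}$ is zero.

Fill in the remaining signs arbitrarily. An eigenvector of $S$ vanishing on the last $k/2$ coordinates would restrict to a nonzero vector in some $E_{p,\theta}$. So there is none. ∎

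## 3. The construction

Fix an even integer $q>k^3$ that is sufficiently large in terms of $k$. The only further requirement on $q$ is (9) below. Let $j$ be even, with $2\le j\le2((k+1)q+1)$, and let $r$ be large. Asymptotic notation refers to $r\to\infty$, and implied constants may depend on $k$ and $q$. Put
$$d=qr+q+4+j,\qquad N=(d+r+1)+k(d+3).$$
Then
$$N=((k+1)q+1)\,r+(k+1)(q+4+j)+3k+1.\tag{1}$$
Since $(k+1)q+1$ is coprime to $2(k+1)$, every large $N$ has this form.

**Padding.** Let $Z$ be a graph on $r+1+j$ vertices in which each component is either $K_{j+1}$, or $K_{j+2}$ minus a perfect matching. For large $r$ such a graph exists. It is $j$-regular and disconnected. Define the $r$-regular graph
$$P=(q-2)K_{r+1}\ \sqcup\ \overline Z .$$
Its eigenvalues lie in $\{r,1,0,-1,-1-j\}$, and $-1-j$ occurs.

**Lemma 5.** *The graph $P$ is DS.*

*Proof.* We first show that $Z$ is DS. Suppose that $Z$ has $a$ components $K_{j+1}$, so that $-1$ has multiplicity $aj$. A cospectral graph is $j$-regular, has as many components as $Z$, and has at most $a$ components of order $j+1$. Counting vertices shows that it has exactly $a$ of them and that all its other components have order $j+2$. So it is isomorphic to $Z$.

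A graph cospectral with $P$ is $r$-regular and has $q-1$ components. Their orders are $r+1+j_i$, with $j_i\ge0$ and $\sum j_i=j$. The $i$th component has a $j_i$-regular complement, so its least eigenvalue is at least $-1-j_i$. Hence some $j_i$ equals $j$, and the other components are cliques. The remaining component is cospectral with $\overline Z$, and so is isomorphic to it. ∎

**The central part.** Take $X$ and $T=\{t_1,\dots,t_k\}$ from Proposition 3. Form $X^+$ by adding a perfect matching of new edges on $T$. By (G3), $T$ generates $X^+$. Put
$$Y_0=X^+\sqcup P.$$
This graph has $d+r+1$ vertices. Its degrees are $r+1$ on $T$ and $r$ elsewhere.

**The bouquets.** For $1\le i\le k$, put
$$g=\Big\lfloor\frac d{20\cdot2^k}\Big\rfloor,\qquad\ell_i=g(2^{k+3}+2^{i-1}),\qquad\ell_i^*=d+6-k-\ell_i .$$
For large $r$ these numbers have two properties.

**(L1)** The $2k$ numbers $\ell_i,\ell_i^*$ lie in $[0.4d,0.6d]$ and differ pairwise by at least $g$.

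**(L2)** The sums $\sum_{i\in I}\ell_i$, for $I\subseteq[k]$, are distinct multiples of $g$.

Let $Y_i$ consist of $k/2+1$ cycles that share one vertex $v_i$ and are otherwise disjoint: one of length $\ell_i$, one of length $\ell_i^*$, and $k/2-1$ triangles. It has $d+3$ vertices.

**The graph $\Gamma$.** Put $V_i=V(Y_i)$. Take the disjoint union of the complements $\overline{Y_0},\dots,\overline{Y_k}$. Add the edges $v_it_i$ for $1\le i\le k$, and all edges among $v_1,\dots,v_k$. The resulting graph $\Gamma$ is connected and $d$-regular on $N$ vertices. Exactly one edge joins any two of the sets $V_i$. The complement $\overline\Gamma$ contains $G$ as an induced subgraph.

**Theorem 6.** *For large $r$, the graph $\Gamma$ is DS.*

The next two sections prove this. Fix a graph $H$ cospectral with $\Gamma$. It is connected and $d$-regular, so the two graphs have the same Laplacian eigenvalues $0=\mu_0<\mu_1\le\mu_2\le\cdots$.

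## 4. The shape of a cospectral graph

We first note that
$$\mu_0+\dots+\mu_k=O(1/d),\qquad\mu_{k+1}\ge d/2.\tag{2}$$
For the first bound, apply Ky Fan's principle to the normalized indicator vectors of $V_0,\dots,V_k$. Their Rayleigh quotients are $k/|V_i|$. For the second, use $L(\overline{Y_i})=|V_i|I-J-L(Y_i)$. On vectors that sum to zero on each $V_i$, the Rayleigh quotient of $L(\Gamma)$ is at least $d-2(r+1)\ge d/2$.

**Lemma 7.** *The vertex set of $H$ has a partition $V'_0,\dots,V'_k$ with $O(1)$ edges between different parts and with $|V'_i|\ge d+1$ for all $i$.*

*Proof.* Take orthonormal Laplacian eigenvectors $\varphi_0,\dots,\varphi_k$ of $H$ for $\mu_0,\dots,\mu_k$. Put $\varphi(v)=\sqrt d\,(\varphi_0(v),\dots,\varphi_k(v))$. For every unit vector $\xi\in\mathbb R^{k+1}$,
$$\sum_{vw\in E(H)}\|\varphi(v)-\varphi(w)\|^2=O(1),\qquad\sum_v\langle\xi,\varphi(v)\rangle^2=d.\tag{3}$$

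Put $\varepsilon=1/(k+2)$. Choose a maximal set of vertices, called representatives, any two of which have fewer than $\varepsilon^2d$ common neighbours. There are at most $k+1$ of them, since the neighbourhoods of $k+2$ would cover more than $(k+\frac32)d>N$ vertices.

Assign each representative to itself. Assign each other vertex $v$ to a representative $w$ with which it has at least $\varepsilon^2d$ common neighbours. Summing over the paths of length two from $v$ to $w$ and using (3) gives $\|\varphi(v)-\varphi(w)\|^2=O(1/d)$.

Suppose that there are at most $k$ representatives, or that two have images within distance $\varepsilon$. Choose a unit vector $\xi$ orthogonal to the images of all representatives, omitting one of the close pair in the second case. Then $|\langle\xi,\varphi(v)\rangle|\le\varepsilon+o(1)$ for every $v$. By (3), $d\le N(\varepsilon+o(1))^2<d$, a contradiction.

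Thus there are $k+1$ parts, and each edge between parts contributes at least $\varepsilon^2-o(1)$ to the first sum in (3). So there are $O(1)$ such edges. Each part then has at least $d-O(1)$ vertices, and hence contains a vertex all of whose neighbours lie in that part. ∎

The next lemma applies both to this partition of $H$ and to the given partition of $\Gamma$. Let $a_i$ be the part sizes and $\mathbf 1_i$ the indicator vectors. Define matrices of order $k+1$ by
$$\mathsf a=\operatorname{diag}(a_i),\qquad\Lambda_{ii'}=\mathbf 1_i^{\mathsf T}L\mathbf 1_{i'},\qquad B_{ii'}=\mathbf 1_i^{\mathsf T}L^2\mathbf 1_{i'}.$$

**Lemma 8.** *The eigenvalues of $\mathsf a^{-1/2}(\Lambda-B/d)\mathsf a^{-1/2}$ are $\mu_i+O(d^{-3})$, for $0\le i\le k$.*

*Proof.* Let $W$ have columns $\mathbf 1_i/\sqrt{a_i}$. The matrix in question is $W^{\mathsf T}(L-L^2/d)W$. The matrix $LW$ has $O(1)$ nonzero entries, each of size $O(d^{-1/2})$.

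Extend $\varphi_0,\dots,\varphi_k$ to an orthonormal eigenbasis, and let $\Pi=\sum_{i\le k}\varphi_i\varphi_i^{\mathsf T}$. By (2), $\|(I-\Pi)W\|\le\frac2d\|LW\|=O(d^{-3/2})$. Hence $W^{\mathsf T}\Pi W=I+O(d^{-3})$. It follows that $W^{\mathsf T}\Pi(L-L^2/d)W$ has eigenvalues
$$(\mu_i-\mu_i^2/d)(1+O(d^{-3}))=\mu_i+O(d^{-3}).$$

The remaining term $W^{\mathsf T}(I-\Pi)(L-L^2/d)W$ equals $(LW)^{\mathsf T}\,\Xi\,(LW)$, where, with $\lambda_i=d-\mu_i$,
$$\Xi=\sum_{i>k}\Big(\frac1{\mu_i}-\frac1d\Big)\varphi_i\varphi_i^{\mathsf T}=\frac1{d^2}\Big(A-\Pi A+\sum_{i>k}\frac{\lambda_i^2}{\mu_i}\varphi_i\varphi_i^{\mathsf T}\Big).$$
Both $\Pi A$ and the last sum lie between $0$ and $\frac2dA^2$ in the positive semidefinite order. Since $A^2$ has diagonal entries $d$, their entries have absolute value at most 2. So the entries of $\Xi$ are $O(d^{-2})$, and the remaining term is $O(d^{-3})$. Weyl's inequality finishes the proof. ∎

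**Lemma 9.** *After renumbering the parts, there are vertices $v'_i\in V'_i$ $(1\le i\le k)$ and distinct vertices $t'_1,\dots,t'_k\in V'_0$ such that the edges of $H$ between parts are exactly the edges $v'_it'_i$ and all edges among $v'_1,\dots,v'_k$. Moreover, $|V'_0|=d+r+1$.*

*Proof.* **The quotient.** In both graphs, $d<a_i\le N-kd\le(1+2/q)d$. Let $\lambda_i(\Lambda)$ denote the eigenvalues of $\Lambda$ in increasing order, starting at $i=0$. Lemma 8 and the min–max principle give
$$\frac{\lambda_i(\Lambda)}{1+2/q}-o(1)\le d\mu_i\le\lambda_i(\Lambda)+o(1).$$
For $\Gamma$ we have $\Lambda=(k+1)I-J$. So, for $H$, each $\lambda_i(\Lambda)$ with $i\ge1$ differs from $k+1$ by less than 1. Also $\Lambda\mathbf 1=0$. The integer matrix $\Lambda-((k+1)I-J)$ therefore has norm less than 1, and so it is zero. Thus exactly one edge of $H$ joins any two parts.

Let $c_v$ be the number of neighbours of $v$ outside its part, and let $\sigma_i$ be the sum of $c_v^2$ over part $i$. The sum of $c_v$ over a part is $k$, so $k\le\sigma_i\le k^2$. Also $B_{ii}=\|L\mathbf 1_i\|^2=\sigma_i+k$. Taking traces in Lemma 8 gives, for both graphs,
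$$\sum_{i=0}^k\mu_i=\sum_{i=0}^k\frac1{a_i}\Big(k-\frac{\sigma_i+k}d\Big)+O(d^{-3}).\tag{4}$$
In $\Gamma$ we have $\sigma_0=k$ and $\sigma_i=k^2$ for $i\ge1$. From now on, $a_i$ and $\sigma_i$ refer to $H$.

**Approximate sizes.** Write $a_i=d+s_i$, numbering the parts so that $s_0$ is largest. Put $s=\sum_is_i=r+3k+1$. Comparing (4) for the two graphs gives
$$O(d^{-2})=\frac kd+\frac1{d+s}-\sum_i\frac1{a_i}=\sum_i\frac{s_i(s-s_i)}{d\,a_i(d+s)}.$$
All terms on the right are nonnegative, so $s_0(s-s_0)=O(d)$. Since $s_0\ge s/(k+1)$ has order $d$, we get $s_i=O(1)$ for $i\ge1$.

**The exact structure.** Define the bounded integers
$$\Delta=\sum_{i\ge1}(s_i-3),\qquad\Delta_0=\sigma_0-k\ge0,\qquad\Delta_1=\sum_{i\ge1}(k^2-\sigma_i)\ge0.$$
Then $a_0=d+r+1-\Delta$ and $d/a_0=q/(q+1)+O(1/d)$. Subtract the two instances of (4) and multiply by $(q+1)^2d^2$. This gives
$$-k(2q+1)\Delta-q(q+1)\Delta_0+(q+1)^2\Delta_1=O(1/d).$$
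The left side is an integer, so it is zero. Multiplying by 4 and reducing modulo $2q+1$ gives
$$\Delta_0+\Delta_1\equiv0\pmod{2q+1}.$$
But $0\le\Delta_0+\Delta_1\le(k+1)k^2<2q+1$. Hence $\Delta_0=\Delta_1=0$, and then $\Delta=0$.

The equality $\sigma_0=k$ says that the $k$ edges leaving $V'_0$ start at distinct vertices. The equality $\sigma_i=k^2$ says that the $k$ edges leaving $V'_i$ all start at one vertex. ∎

Let $Y'_i$ be the complement of $H[V'_i]$. The graph $Y'_0$ has degree $r+1$ at each $t'_i$ and degree $r$ elsewhere. Put
$$M_i=A(Y_i)-J,\qquad M'_i=A(Y'_i)-J.$$

**Lemma 10.**

*(a) For $i\ge1$, the graph $Y'_i$ has $d+3$ vertices. It consists of $k/2+1$ cycles meeting only at $v'_i$, called* petals*, and possibly some further components that are cycles, called* free cycles*.*

*(b) The total number of petals and free cycles in $Y'_1,\dots,Y'_k$ is at most $2k^2$.*

*(c) The eigenvalue $-1$ has multiplicity greater than $|V_0|-4r$ in both $M_0$ and $M'_0$.*

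*Proof.* Put $Y=\bigsqcup_{i=0}^kY_i$ and $Y'=\bigsqcup_{i=0}^kY'_i$. The matrices $A(Y)+I+A(\Gamma)$ and $A(Y')+I+A(H)$ have rank at most $3k+1$. So the multiplicities of any real number as an eigenvalue of $Y$ and of $Y'$ differ by at most $6k+2$.

For $i\ge1$, the graph $Y_i-v_i$ is a union of $k/2+1$ paths. Hence every eigenvalue of $Y_i$ has multiplicity at most $k/2+2$.

(a) In $Y'_i$, the vertex $v'_i$ has degree $s_i-1+k$ and all other vertices have degree $s_i-1$. This is impossible if $s_i=1$. If $s_i=2$, then $Y'_i$ is a star together with $(d-k)/2$ disjoint edges, so the eigenvalue $1$ has multiplicity at least $(d-k)/2$ in $Y'$. Its multiplicity in $Y$ is at most $|V(X)|+|V(Z)|+O(1)=3r+O(1)$, a contradiction.

Thus $s_i\ge3$ for all $i\ge1$. Since $\Delta=0$, equality holds throughout. The description of $Y'_i$ follows from its degrees.

(b) The number 2 is not an eigenvalue of $P$. By (G2), its multiplicity in $Y$ is at most $k+k(k/2+2)$. Each free cycle contributes an eigenvalue 2 to $Y'$, so there are at most $k^2/2+9k+2$ free cycles. There are $k^2/2+k$ petals.

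(c) The multiplicity of $-1$ in $Y_0$ is at least $(q-2)r$. By (a) and (b), its multiplicity in each of $Y'_1,\dots,Y'_k$ is $O(1)$. So its multiplicity in each of $Y'_0$, $M_0$ and $M'_0$ is at least $(q-2)r-O(1)=|V_0|-3r-O(1)$. ∎

## 5. Decoding the characteristic polynomial

### 5.1. A determinant formula

We derive a formula for any graph with the structure in Lemmas 9 and 10, allowing free cycles. We use unprimed notation, and later add primes for $H$. Put
$$x=u+u^{-1},\qquad\gamma=\frac1{x-2}=\frac u{(1-u)^2}.$$

**The central part.** Let $R$ be the $k\times k$ submatrix of $(xI-M_0)^{-1}$ indexed by $t_1,\dots,t_k$, and put $E=J-I-R$. The entries of $R$ vanish at $u=0$. By Lemma 10(c),
$$\det(xI-M_0)=(x+1)^{|V_0|-4r}f(x),$$
where $f$ is monic of degree $4r$ and vanishes at every eigenvalue of $M_0$. So the entries of $fR$ are polynomials in $x$ of degree less than $4r$. Put $F(u)=u^{4r}f(u+u^{-1})$. This is a polynomial with $F(0)=1$.

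**The other parts.** Fix $i\ge1$. Let $A^\circ=A(Y_i-v_i)$, let $R^\circ=(xI-A^\circ)^{-1}$, and let $b$ be the indicator vector of the neighbours of $v_i$ in $Y_i$. In products and sums over cycles, $\ell$ denotes the length of the cycle. The standard characteristic polynomials of paths and cycles give
$$\pi_i:=\det(xI-A^\circ)=\frac{u^{-(d+2)}}{(1-u^2)^{k/2+1}}\prod_{\text{petals of }Y_i}(1-u^{2\ell})\prod_{\text{free cycles of }Y_i}(1-u^\ell)^2 .$$
Along a petal, the entries of $R^\circ b$ are $(u^a+u^{\ell-a})/(1+u^\ell)$ for $1\le a<\ell$. Put $\zeta=x-b^{\mathsf T}R^\circ b$. Then
$$z_i:=u\zeta=1-(k+1)u^2-2(1-u^2)\sum_{\text{petals of }Y_i}\frac{u^\ell}{1+u^\ell}.\tag{5}$$

From $A^\circ\mathbf 1=2\cdot\mathbf 1-b$ we get $R^\circ\mathbf 1=\gamma(\mathbf 1-R^\circ b)$. Since $b^{\mathsf T}\mathbf 1=k+2$, it follows that
$$1+b^{\mathsf T}R^\circ\mathbf 1=\gamma(k+\zeta),\qquad1+\mathbf 1^{\mathsf T}R^\circ\mathbf 1=1+(d+3)\gamma-\gamma^2(k+\zeta).$$
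Define
$$\alpha(z)=\big(1+(d+3)\gamma+k\gamma^2\big)z+k^2u\gamma^2,\qquad\beta(z)=1+(d+3)\gamma-k\gamma^2-\frac{\gamma^2}uz.$$
By the matrix determinant lemma, the principal minor of $xI-M_i$ obtained by deleting $v_i$ is $\pi_i\beta(z_i)$. The same lemma and block inversion give
$$\det(xI-M_i)=\pi_i\Big(\zeta\,(1+\mathbf 1^{\mathsf T}R^\circ\mathbf 1)+(1+b^{\mathsf T}R^\circ\mathbf 1)^2\Big)=\frac{\pi_i\,\alpha(z_i)}u.$$
The coefficients of $\alpha$ and $\beta$ are regular at $u=0$, and
$$\alpha(z)\equiv z,\qquad\beta(z)\equiv1\pmod u.\tag{6}$$

**The whole graph.** The matrix $(x+1)I+A$ is the sum of $\bigoplus_i(xI-M_i)$ and the adjacency matrix of the edges between parts. Its Schur complement on $v_1,\dots,v_k$ is $\operatorname{diag}\big(\alpha(z_i)/(u\beta(z_i))\big)+E$. Up to a nonzero factor depending only on $u,k,d,r$, its determinant is therefore
$$\Phi=F\prod_{\text{petals}}(1-u^{2\ell})\prod_{\text{free cycles}}(1-u^\ell)^2\cdot\det\Big(\operatorname{diag}\big(\alpha(z_i)\big)+u\operatorname{diag}\big(\beta(z_i)\big)E\Big).\tag{7}$$
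Since $\Gamma$ and $H$ are cospectral,
$$\Phi=\Phi'.\tag{8}$$

**Degrees.** The *degree* of a rational function of $u$ is the larger of the degrees of its numerator and denominator in lowest terms. It is subadditive under the four field operations. A nonzero rational function vanishes at $0$ to order at most its degree.

The polynomial $F$ and the entries of $R$ have degree at most $8r$. Below we consider functions built from these, from constants, and from powers $u^\ell$ with $1\le\ell\le w$, where $w\ge r$. By Lemma 10(b), the number of field operations used will be bounded in terms of $k$ alone. So these functions have degree at most $Kw$, where the integer $K$ depends only on $k$. In particular $K$ does not depend on $q$, since $d$ enters only as a coefficient.

Put $\kappa=10kK$. Our remaining requirement on $q$ is
$$q\ge40\cdot2^k\kappa^{2k^2+1},\qquad\text{which ensures that}\qquad g>\kappa^{2k^2+1}r.\tag{9}$$

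### 5.2. Recovering the bouquets

**Lemma 11.** *After renumbering $V'_1,\dots,V'_k$, we have $(Y'_i,v'_i)\cong(Y_i,v_i)$ for $1\le i\le k$.*

*Proof.* In this proof, a cycle means a petal or a free cycle. By Lemma 10(b), there is $w\in\{r,\kappa r,\dots,\kappa^{2k^2}r\}$ such that no cycle of $H$ has length in $(w,\kappa w]$. By (9), $\kappa w<g$, so the same holds for $\Gamma$. Call a cycle *long* if its length exceeds $\kappa w$. The long cycles of $\Gamma$ are its $2k$ non-triangular petals.

For each long cycle $c$, of length $\ell(c)$, replace the corresponding occurrences of $u^{\ell(c)}$ in (5) and (7) by a new variable $\xi_c$. The result is a power series in $u$ and the $\xi_c$. By (6), its value at $u=0$ is
$$\prod_{\text{long petals}}(1-\xi_c^2)\prod_{\text{long free cycles}}(1-\xi_c)^2\ \prod_{i=1}^k\Big(1-2\sum_{\text{long petals of }Y_i}\frac{\xi_c}{1+\xi_c}\Big).$$
This equals $1-2\sum_c\xi_c$ plus terms of higher degree. Expanding to first order in the $\xi_c$ therefore gives
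$$\Phi\equiv\Phi_0+\sum_{c\text{ long}}u^{\ell(c)}\Phi_c\pmod{u^{2\ell_{\min}}},\qquad\Phi_c(0)=-2.\tag{10}$$
Here $\ell_{\min}$ is the least length of a long cycle, and $\Phi_0$ and the $\Phi_c$ are rational functions of degree at most $Kw$. The same holds for $H$, with $\Phi'=\Phi'_0$ if $H$ has no long cycle.

By (8), the difference $\Phi_0-\Phi'_0$ vanishes to order greater than $\kappa w>2Kw$. So it is zero. By (10), $\Phi-\Phi_0$ vanishes to order exactly $\ell_{\min}$, since the leading coefficients all have the same sign. Hence $H$ has long cycles, and $\ell'_{\min}=\ell_{\min}\ge0.4d$. In particular, each $Y'_i$ has at most two long cycles.

Multiply (10) and its primed version by the product of the denominators of all the $\Phi_c$ and $\Phi'_c$, each normalized to have constant term 1. There are at most $4k$ of them. We obtain
$$\sum_{c\text{ long in }\Gamma}u^{\ell(c)}p_c(u)\equiv\sum_{c\text{ long in }H}u^{\ell(c)}p'_c(u)\pmod{u^{\lfloor0.8d\rfloor}},$$
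where the polynomials $p_c,p'_c$ have constant term $-2$ and degree at most $w_1=4kKw<g/2$.

Let $\ell$ be a long length of $\Gamma$. By (L1), the only exponent in $[\ell-w_1,\ell]$ with a nonzero coefficient on the left is $\ell$. So $H$ has a long cycle with some length $\ell'\in[\ell-w_1,\ell]$.

These $2k$ intervals are separated by gaps larger than $w_1$, and $H$ has at most $2k$ long cycles. Hence there is exactly one for each interval, and there are no others. The coefficient of $u^{\ell'}$ on the right is then $-2$, which forces $\ell'=\ell$. So the long lengths of the two graphs agree.

Counting the vertices other than the $v'_i$ in $Y'_1,\dots,Y'_k$ gives
$$k(d+2)=\sum_{\text{petals}}(\ell-1)+\sum_{\text{free cycles}}\ell .$$
At least $k(k/2-1)$ petals of $H$ are not long, and each contributes at least 2. In $\Gamma$, the long petals and $k(k/2-1)$ triangles already account for the whole sum. Hence $H$ has no free cycles, and all its petals that are not long are triangles.

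Each $Y'_i$ now has exactly two long petals, and their lengths sum to $d+6-k$. So they form one of the pairs $\{\ell_a,\ell_a^*\}$. ∎

We renumber the $v'_i$ and $t'_i$ accordingly. Then $z'_i=z_i$ for all $i$.

### 5.3. Recovering the central part

**Lemma 12.** *We have $\det(xI-M_0)=\det(xI-M'_0)$ and $R=R'$.*

*Proof.* Put $\psi=\alpha/\beta$. Cancelling common factors in (8) gives
$$F\det\big(\operatorname{diag}(\psi(z_i))+uE\big)=F'\det\big(\operatorname{diag}(\psi(z_i))+uE'\big).\tag{11}$$
Let $z_*$ be the expression (5) with the two long petals omitted from the sum. It does not depend on $i$, and $z_i-z_*$ vanishes to order exactly $\ell_i$.

Put $\tau_i=\psi(z_i)-\psi(z_*)$. Since $\alpha$ and $\beta$ are affine in $z$, (6) shows that $\tau_i/(z_i-z_*)$ equals 1 at $u=0$. So $\tau_i$ also vanishes to order exactly $\ell_i$.

Let $\Theta=\psi(z_*)I+uE$ and $\Theta'=\psi(z_*)I+uE'$. Expanding (11) in principal minors gives
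$$\sum_{I\subseteq[k]}\Big(\prod_{i\in I}\tau_i\Big)\Big(F\det\Theta_{[k]\setminus I}-F'\det\Theta'_{[k]\setminus I}\Big)=0.$$
Each difference in brackets is regular at $0$ and has degree at most $2Kr<g$. If it is nonzero, it therefore vanishes to an order in $[0,g)$. By (L2), the nonzero summands vanish to pairwise distinct orders, so they cannot cancel. Hence every difference is zero.

Taking $I=[k]$ gives $F=F'$. The principal minors of orders one and two then give $E_{ii}=E'_{ii}$ and $E_{ii'}^2=(E'_{ii'})^2$. For $i\ne i'$, both $E_{ii'}$ and $E'_{ii'}$ equal 1 at $u=0$. Thus $E=E'$, and so $R=R'$. ∎

*Proof of Theorem 6.* Expanding $R=R'$ in powers of $1/x$ gives
$$e_{t_i}^{\mathsf T}M_0^ae_{t_{i'}}=e_{t'_i}^{\mathsf T}(M'_0)^ae_{t'_{i'}}\qquad(a\ge0).$$
So the assignment $M_0^ae_{t_i}\mapsto(M'_0)^ae_{t'_i}$ defines an isometry between invariant subspaces, and it intertwines $M_0$ and $M'_0$. These symmetric matrices have the same characteristic polynomial, so their restrictions to the orthogonal complements are also orthogonally similar. We obtain an orthogonal map $\Omega:\mathbb R^{V_0}\to\mathbb R^{V'_0}$ with
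$$\Omega M_0=M'_0\Omega,\qquad\Omega e_{t_i}=e_{t'_i}.$$

The matrix $M_0+(d+1)I$ is the principal submatrix of $L(\Gamma)$ on $V_0$. It is invertible because $\Gamma$ is connected, and it maps $\mathbf 1$ to $\sum_ie_{t_i}$. The same statements hold for $H$. Hence $\Omega\mathbf 1=\mathbf 1$, and therefore
$$\Omega A(Y_0)=A(Y'_0)\Omega.$$

Let $v\in V(X^+)$. Since $T$ generates $X^+$, the vector $e_v$ is an integer combination of vectors $A(Y_0)^ae_{t_i}$. So $\Omega e_v$ is an integer vector. It has norm 1 and coordinate sum 1, so it is a standard basis vector.

Thus $\Omega$ induces an isomorphism from $X^+$ onto a union of components of $Y'_0$, taking each $t_i$ to $t'_i$. The rest of $Y'_0$ is cospectral with $P$, and hence isomorphic to $P$ by Lemma 5. Together with Lemmas 9 and 11, this gives $H\cong\Gamma$. ∎

## 6. Distance matrices

Distance-cospectral graphs can have different diameters and different numbers of edges, as the examples in [3] show. The next result rules this out when one of the graphs is regular and sufficiently dense.

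**Proposition 13.** *Let $\Gamma$ be any $d$-regular graph on $N$ vertices with $1\le d\le N/1000$. If a connected graph $H$ has the same $D$-, $D^L$- or $D^Q$-spectrum as $\overline\Gamma$, then $\overline H$ is cospectral with $\Gamma$.*

*Proof.* The graph $\overline\Gamma$ has diameter two, so $D(\overline\Gamma)=J-I+A(\Gamma)$. Write $D(H)=J-I+B$, where $B$ is a nonnegative integer matrix with zero diagonal. Put
$$t_v=\sum_wB_{vw},\qquad W_v=\sum_wB_{vw}(B_{vw}-1)\ge0,\qquad W=\sum_vW_v.$$
It suffices to prove that $W=0$ and that $t_v=d$ for all $v$. In that case $B=A(\overline H)$ and $\overline H$ is $d$-regular, so each of the three spectra determines the spectrum of $B$. Note that
$$\operatorname{tr}D(H)^2=N(N-1)+3\sum_vt_v+W.\tag{12}$$

**The matrices $D^L$ and $D^Q$.** Equality of traces gives $\sum_vt_v=Nd$. The trace of the square is $\sum_v(N-1+t_v)^2+\operatorname{tr}D(H)^2$. It exceeds the value for $\overline\Gamma$ by $\sum_v(t_v-d)^2+W$, so both terms vanish.

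**The matrix $D$.** Here (12) gives
$$\sum_{v,w}(B_{vw}^2+2B_{vw})=3\sum_vt_v+W=3Nd.\tag{13}$$
The eigenvalues of $J+B$ are those of $J+A(\Gamma)$, so they lie in $[-d,N+d]$. Hence $\big((N+d)I-J-B\big)(J+B+dI)$ is positive semidefinite. Evaluating its quadratic form at $\mathbf 1$ and using (13) gives
$$\sum_v(t_v-d)^2\le\frac{N+2d}3\,W.\tag{14}$$

Call $v$ *thin* if its closed neighbourhood in $H$ has at most $N/2$ vertices. A thin vertex has $t_v\ge N/2$. Two vertices at distance at least three have disjoint closed neighbourhoods, so one of them is thin. Therefore $W\le2\sum_{v\text{ thin}}W_v$. We claim that
$$W_v\le1.1\,t_v^2/N\qquad\text{for every thin }v.\tag{15}$$

By (13), some vertex $o$ satisfies $\sum_w(B_{ow}^2+2B_{ow})\le3d$. Its closed neighbourhood $U$ misses at most $d$ vertices, so $o$ is not thin. Let $v$ be thin, let $b\ge1$ be its distance from $o$, and put $y_w=\min\{B_{vw},b\}$. The triangle inequality gives $B_{vw}\le b+B_{ow}$. Hence
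$$W_v\le\sum_wy_w(y_w-1)+b\sum_w(B_{ow}^2+2B_{ow})\le\sum_wy_w(y_w-1)+3bd.$$

Suppose that $b\le2$. Then $y_w\in\{0,1,2\}$, and at least $N/2$ of the $y_w$ are nonzero. So $\sum_wy_w(y_w-1)\le2t_v-N\le t_v^2/N$. Also $3bd\le0.024\,t_v^2/N$. This gives (15).

Suppose that $b\ge3$. For $w\in U$ we have $y_w\in[b-2,b]$. These values have mean $\tau\ge b-2\ge1$ and variance at most 1. Thus $\sum_{w\in U}y_w(y_w-1)\le|U|(\tau^2+1-\tau)\le N\tau^2$, and
$$W_v\le N\tau^2+db(b+2)\le(N+15d)\tau^2.$$
Since $t_v\ge(N-d)\tau$, this again gives (15).

Combining (14) and (15) yields
$$0.998^2\sum_{v\text{ thin}}t_v^2\le\frac{1.002\cdot2.2}3\sum_{v\text{ thin}}t_v^2.$$
So there are no thin vertices. Hence $W=0$, and (14) gives $t_v=d$ for every $v$. ∎

*Proof of Theorem 1.* Let $N\ge Cn$, where $C$ is a sufficiently large absolute constant. Write $N$ in the form (1). Then $r$ is large enough for all the preceding arguments, and $n\le r/40$.

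Construct $\Gamma$ as in Section 3. Its complement $\overline\Gamma$ is regular, has diameter two, and contains $G$ as an induced subgraph. By Theorem 6, $\Gamma$ is DS, so $\overline\Gamma$ is determined by each of $A$, $L$ and $Q$. Since $d<N/(k+1)<N/1000$, Proposition 13 shows that $\overline\Gamma$ is also determined by each of $D$, $D^L$ and $D^Q$. ∎
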